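# The moduli space $\overline M_{0,7}$ is not a Mori dream space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $\overline M_{0,7}$, the moduli space of stable rational curves with seven marked points, has a pseudo-automorphism of infinite order over any algebraically closed field of characteristic different from $2$. Its pseudoeffective cone therefore has infinitely many extremal rays, and its Cox ring is not finitely generated. In characteristic zero this settles the last case of a question of Hu and Keel.

The symmetry comes from a K3 surface. Over $\mathbb C$ we prove that $\overline M_{0,7}$ is birational to the quotient of the Hilbert square of the singular K3 surface of discriminant $3$ by a group of order $3$. This identifies the full group of pseudo-automorphisms.

## 1. Introduction

**1.1.** Let $X$ be a smooth projective rational variety over an algebraically closed field $k$. We write $\overline{\operatorname{Eff}}(X)\subset \operatorname{Pic}(X)_{\mathbb R}$ for the closed cone spanned by the effective divisors. The variety $X$ is a *Mori dream space* if its Cox ring $\bigoplus_{L\in \operatorname{Pic}(X)}H^0(X,L)$ is finitely generated. In that case $\overline{\operatorname{Eff}}(X)$ is polyhedral, being spanned by the degrees of the generators.

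A *pseudo-automorphism* of $X$ is a birational self-map which is an isomorphism in codimension one. Such maps form a group $\operatorname{PsAut}(X)$. This group permutes the prime divisors of $X$, and so acts linearly on $\operatorname{Pic}(X)$, preserving $\overline{\operatorname{Eff}}(X)$.

**1.2.** When they introduced Mori dream spaces, Hu and Keel [HK] asked whether $\overline M_{0,n}$ is one. In characteristic zero the answer is yes for $n\leqslant 6$; see [C]. Castravet and Tevelev [CT2] showed that it is no for $n\geqslant 134$. The bound was lowered to $13$ in [GK], to $10$ in [HKL], and to $8$ by Mullane [Mu]. In positive characteristic the answer is no for $n\geqslant 10$ [CLTU]. As far as we know, the case $n=7$ has remained open in every characteristic.

**1.3.** From now on $M=\overline M_{0,7}$. This is a smooth projective fourfold whose boundary is a simple normal crossings divisor [Kn]. We denote by $D_I=D_{I^c}$ the boundary divisor along which the points labelled by $I$ come together. There are $21$ divisors $D_{ij}$ and $35$ divisors $D_{ijl}$.

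**1.4. Theorem (A symmetry of infinite order).** *If $\operatorname{char}k\neq 2$, then $M$ has a pseudo-automorphism $\varphi$ of infinite order.*

By contrast, over $\mathbb C$ the group of biregular automorphisms of $M$ is the symmetric group $\mathfrak S_7$ [BM].

**1.5. Theorem (The effective cone).** *Suppose that $\operatorname{char}k\neq 2$.*

(*a*) *The images of the divisors $D_{ijl}$ under the powers of $\varphi$ span infinitely many extremal rays of $\overline{\operatorname{Eff}}(M)$.*

(*b*) *For every $n\geqslant 7$ the cone $\overline{\operatorname{Eff}}(\overline M_{0,n})$ is not polyhedral, and $\overline M_{0,n}$ is not a Mori dream space.*

Thus, in characteristic zero, $\overline M_{0,n}$ is a Mori dream space if and only if $n\leqslant 6$.

**1.6. The construction.** Consider the rational function
$$H(a_1:a_2:a_3)=\frac{a_1a_2a_3}{(a_1-a_2)(a_1-a_3)(a_2-a_3)} \tag{1.6.1}$$
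on $\mathbb P^2$. We will show that $M$ is birational to the quotient of the hypersurface
$$\widetilde M=\bigl\{(p,p',\mu)\in \mathbb P^2\times\mathbb P^2\times\mathbb G_m \;\bigm|\; \mu^3=H(p)/H(p')\bigr\} \tag{1.6.2}$$
by the involution $\iota(p,p',\mu)=(p',p,\mu^{-1})$. Here $p$ and $p'$ range over the open set where $H$ is defined and nonzero.

The general level curve of $H$ is an elliptic curve. Translation by a suitable section of this pencil is a birational map $g$ of $\mathbb P^2$, of infinite order, which preserves $H$. The map $\varphi$ is induced by $(p,p',\mu)\mapsto(gp,gp',\mu)$. It contracts no divisor because it preserves, up to a scalar, a tricanonical form on $M$ whose order of vanishing detects the prime divisors of $M$.

**1.7. A K3 surface.** Now let $k=\mathbb C$ and put $f(u)=u(u-1)$. The equation $z^3=f(u)f(w)$ defines a cyclic triple cover of $\mathbb P^1\times \mathbb P^1$, branched along three fibres of each ruling. Its minimal resolution $S$ is the K3 surface of Picard number $20$ and discriminant $3$ [SI], [Vi]. Let $Y=S^{[2]}$ be the Hilbert scheme of two points on $S$. We write $\tau$ both for a generator of the covering group and for the automorphism it induces on $Y$.

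**1.8. Theorem (The hyperkähler model).** *Suppose that $k=\mathbb C$.*

(*a*) *There is a birational map $M\dashrightarrow Y/\langle\tau\rangle$ which contracts exactly the $21$ divisors $D_{ij}$, and whose inverse contracts no divisor.*

(*b*) *The element $\tau$ is central in $\operatorname{Bir}(Y)$, and $\operatorname{PsAut}(M)\cong \operatorname{Bir}(Y)/\langle\tau\rangle$.*

(*c*) *The quotient of $\operatorname{Pic}(M)_{\mathbb Q}$ by the span of the $D_{ij}$ is $\operatorname{Pic}(Y)_{\mathbb Q}$. The quotient map takes the cone of effective classes of $M$ onto that of $Y$.*

**1.9. Relation with other work, I.** The search for extremal divisors on $\overline M_{0,n}$ outside the boundary began with Keel and Vermeire [Ve]. Further examples on $\overline M_{0,7}$ were found in [CT1], [O], and [DGJ], and a great many more by computer in [DJ]. Theorem 1.5 shows that no finite list can be complete.

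The negative results of [CT2], [GK], [HKL], and [CLTU] proceed by mapping a modification of $\overline M_{0,n}$ onto a blown-up toric surface. The result of [Mu] uses moving curves coming from strata of meromorphic differentials. Our proof uses neither method. It recovers the non-finite generation in those papers when $\operatorname{char}k\neq2$. It adds the case $n=7$ in characteristic zero, and the cases $n=7,8,9$ in odd characteristic.

**1.10. Relation with other work, II.** Several of our ingredients are known. The relation $-3K_M\sim\sum D_{ij}$ is a case of the canonical class formula in [KMc], and birational models of $M$ associated with symmetric divisors were studied by Moon [Mo]. Proposition 2.3 is an instance of the standard fact that crepant birational maps between terminal models are isomorphisms in codimension one (compare [KM, §3.8]). Deducing non-finite generation from an infinite Cremona orbit of divisors is the method of Mukai [Mk].

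The automorphism group of $S$ was computed by Vinberg [Vi]. The Hilbert square of the other surface in Vinberg's paper is studied in [DGKKW]. Symplectic actions of the alternating group $\mathfrak A_7$ on fourfolds of $K3^{[2]}$ type are known from lattice theory [HM], [W]. We have not seen the connection with $\overline M_{0,7}$ elsewhere.

**1.11. Limitations.** Our argument does not cover characteristic $2$, where the pencil defined by $H$ acquires an additional reducible member; see §4.4. Also, Theorem 1.8(*c*) identifies only a projection of the effective cone. We do not list all the extremal rays of $\overline{\operatorname{Eff}}(M)$.

**1.12. Organization of the paper.** In §2 we introduce the tricanonical form and give a criterion for a birational map to be a pseudo-automorphism. In §3 we construct the model (1.6.2) and compute the form on it. In §4 we construct $g$ and prove Theorems 1.4 and 1.5. Theorem 1.8 is proved in §5, and is not needed for the other results.

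## 2. A tricanonical form on $\overline M_{0,7}$

**2.1. The form.** Place the seventh point at $\infty$ and call the others $t_1,\dots,t_6$. This presents $M_{0,7}$ as the quotient of an open subset of $\mathbb A^6$ by the affine group. For any list of variables, $\Delta$ denotes the product of their differences $t_i-t_j$, $i<j$. In the chart $t_1=0$, $t_2=1$ we set
$$\theta=\frac{(dt_3\wedge dt_4\wedge dt_5\wedge dt_6)^{3}}{\Delta(t_1,\dots,t_6)}.$$
This is a rational section of $\mathcal O_M(3K_M)$.

We will also need its pullback to $\mathbb A^6$. Let $V=\sum\partial/\partial t_i$ and $V'=\sum t_i\,\partial/\partial t_i$, and let $\eta$ be the contraction of $dt_1\wedge\dots\wedge dt_6$ with $V$ and $V'$. Write $t_i=b+\kappa t_i'$ with $t_1'=0$ and $t_2'=1$. Then $\eta=\pm\kappa^5\,dt_3'\wedge\dots\wedge dt_6'$ and $\Delta(t)=\kappa^{15}\Delta(t')$. Hence the pullback is
$$\theta=\pm\frac{\eta^{3}}{\Delta(t_1,\dots,t_6)}. \tag{2.1.1}$$
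In particular, permuting the first six points changes $\theta$ at most by a sign.

**2.2. Lemma.** *The divisor of $\theta$ on $M$ is $-\sum D_{ij}$.*

*Proof:* The form has no zeros or poles on $M_{0,7}$. Every boundary divisor is $D_I$ for a subset $I\subset\{1,\dots,6\}$ of size $m\in\{2,3,4,5\}$. By symmetry we may assume that $1\in I$ and $2\notin I$.

In the chart $t_1=0$, $t_2=1$, write $t_i=\epsilon s_i$ for $i\in I\setminus\{1\}$, with one of the $s_i$ equal to $1$. Then $\epsilon$, the other $s_i$, and the remaining $t_j$ are coordinates near a general point of $D_I=\{\epsilon=0\}$. The $4$-form $dt_3\wedge\dots\wedge dt_6$ vanishes there to order $m-2$, and $\Delta$ vanishes to order $\binom m2$. The order of $\theta$ is thus $3(m-2)-\binom m2$, which equals $-1,0,0,-1$ for $m=2,3,4,5$. The cases $m=2$ and $m=5$ are exactly the divisors $D_{ij}$. $\square$

By a *divisorial valuation* of $k(M)$ we mean the order of vanishing along a prime divisor on some normal birational model of $M$. The order $\operatorname{ord}_v(\theta)$ of $\theta$ along such a divisor depends only on the valuation $v$.

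**2.3. Proposition (A criterion for pseudo-automorphisms).**

(*a*) *A divisorial valuation $v$ of $k(M)$ comes from a prime divisor on $M$ if and only if $\operatorname{ord}_v(\theta)\leqslant 0$.*

(*b*) *A birational self-map $\psi$ of $M$ such that $\psi^*\theta\in k^*\theta$ is a pseudo-automorphism.*

*Proof:* (*a*) One implication is Lemma 2.2. For the other, suppose that the centre of $v$ on $M$ has codimension $c\geqslant2$. Near a general point of the centre choose coordinates $z_1,\dots,z_4$ so that the centre is $z_1=\dots=z_c=0$, and so that each $D_{ij}$ containing it is defined by one of $z_1,\dots,z_c$. Put $s=v(z_1)+\dots+v(z_c)\geqslant 2$.

The form $dz_1\wedge\dots\wedge dz_4/(z_1\cdots z_c)$ has at worst a simple pole along $v$, as one sees by writing each of $z_1,\dots,z_c$ as a unit times a power of a uniformizer. Therefore $dz_1\wedge\dots\wedge dz_4$ has order at least $s-1$. By Lemma 2.2,
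$$\operatorname{ord}_v(\theta)\geqslant 3(s-1)-s=2s-3\geqslant 1 .$$

(*b*) The map $\psi$ permutes the divisorial valuations and preserves the function $v\mapsto\operatorname{ord}_v(\theta)$. By (*a*) it permutes the prime divisors of $M$. So neither $\psi$ nor $\psi^{-1}$ contracts a divisor. $\square$

## 3. A double cover of $\overline M_{0,7}$

Let $\omega=d\log(a_1/a_3)\wedge d\log(a_2/a_3)$, a rational $2$-form on $\mathbb P^2$. In this section we construct the model (1.6.2), and express $\theta$ in terms of $H$ and $\omega$.

**3.1. Residues.** Suppose that a subvariety $Z$ of a smooth variety is cut out transversally by equations $A_1=\dots=A_r=1$. Let $\alpha$ be a form of top degree on the ambient variety. Locally $\alpha=d\log A_1\wedge\dots\wedge d\log A_r\wedge\rho$, and $\rho|_Z$ does not depend on the choice of $\rho$. We denote it by $\alpha/(d\log A_1\wedge\dots\wedge d\log A_r)$.

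If $V_1,\dots,V_r$ are vector fields, the contraction of $\alpha$ with them restricts on $Z$ to
$$\pm\det\bigl(V_i\log A_j\bigr)\cdot\frac{\alpha}{d\log A_1\wedge\dots\wedge d\log A_r}. \tag{3.1.1}$$
Indeed, every other term of the contraction contains one of the $d\log A_j$. Here $V\log A$ means $V(A)/A$.

**3.2. Theorem (The double cover).** *There is a birational equivalence between $M$ and $\widetilde M/\langle\iota\rangle$ under which the pullback of $\theta$ to $\widetilde M$ is*
$$\pm H(p)H(p')\left(\frac{\omega(p)\wedge\omega(p')\wedge d\log\mu}{d\log\Phi}\right)^{3},\qquad\text{where }\ \Phi=\mu^3\,\frac{H(p')}{H(p)} . \tag{3.2.1}$$

The proof occupies §3.3–§3.6. We first find a double cover of $M$ which is birational to a torus, and then change coordinates on that torus.

**3.3. The cover.** Given $t\in\mathbb A^6$, set
$$P(x)=(x-t_1)(x-t_2)(x-t_3),\qquad Q(x)=(x-t_4)(x-t_5)(x-t_6).$$
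Let $W\subset \mathbb A^6$ be the locus where the $t_i$ are distinct, $P(0)=Q(0)$, and $P(1)=Q(1)$. On $W$ we have
$$P-Q=c\,x(x-1) \tag{3.3.1}$$
for a nowhere zero function $c$. No $t_i$ equals $0$ or $1$ on $W$, since $P$ and $Q$ have no common root.

For a general point of $\mathbb A^6$, the polynomial $P-Q$ is a quadratic with distinct roots. Each ordering of the roots determines a unique affine change of coordinate sending them to $0$ and $1$. Therefore $W\to M$ is generically an étale double cover, with covering involution $t_i\mapsto 1-t_i$.

**3.4. The torus.** Put $\xi_i=t_i/(t_i-1)$, so that $t_i=\xi_i/(\xi_i-1)$ and $t_i-1=1/(\xi_i-1)$. The equations of $W$ become
$$\xi_1\xi_2\xi_3=\xi_4\xi_5\xi_6,\qquad (1-\xi_1)(1-\xi_2)(1-\xi_3)=(1-\xi_4)(1-\xi_5)(1-\xi_6). \tag{3.4.1}$$
Set $\Phi=\xi_4\xi_5\xi_6/(\xi_1\xi_2\xi_3)$; in §3.6 this will become the function $\Phi$ of the theorem. Let $\widehat T\subset\mathbb G_m^6$ be the subtorus $\Phi=1$, and let $T$ be the quotient of $\widehat T$ by the scalars. Then $T$ is a torus of dimension $4$.

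On $\widehat T$ the second equation in (3.4.1) has the form $\ell(\xi)+q(\xi)=0$, with $\ell$ homogeneous linear and $q$ homogeneous quadratic. When the $\xi_i$ are distinct, $\ell$ and $q$ do not both vanish, since otherwise the two triples would have the same elementary symmetric functions. So neither vanishes on $W$. Conversely, if $\ell(\xi)q(\xi)\neq0$, exactly one multiple of $\xi$ in $\widehat T$ satisfies the equation, namely $-\ell(\xi)\xi/q(\xi)$.

It follows that $W\to T$ is an open immersion. The covering involution becomes $\xi\mapsto\xi^{-1}$.

Let $\nu$ be the invariant volume form on $T$ whose pullback to $\widehat T$ is the contraction of $(d\log\xi_1\wedge\dots\wedge d\log\xi_6)/d\log\Phi$ with the Euler field $\mathcal E=\sum\xi_i\,\partial/\partial\xi_i$.

**3.5. Proposition.** *The pullback of $\theta$ to $T$ is $\pm H(\xi_1:\xi_2:\xi_3)\,H(\xi_4:\xi_5:\xi_6)\,\nu^{3}$.*

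*Proof:* Let $\varepsilon_i=1$ for $i\leqslant3$ and $\varepsilon_i=-1$ for $i\geqslant4$. Then $W$ is cut out by $A_0=A_1=1$, where
$$A_0=\prod t_i^{\varepsilon_i},\qquad A_1=\prod(t_i-1)^{\varepsilon_i}.$$
We have $\Phi=A_1/A_0$. On $W$ put
$$N=P(0)P(1)=\prod_{i\leqslant3}t_i(t_i-1)=\prod_{i\geqslant4}t_i(t_i-1).$$

The logarithmic derivative of $P/Q$ is $\sum\varepsilon_i/(x-t_i)$. At a point where $P=Q$ it also equals $(P-Q)'/P$. Evaluating at $x=0$ and $x=1$, and also comparing coefficients of $x^2$ in (3.3.1), we find that on $W$
$$\sum\frac{\varepsilon_i}{t_i}=\frac{c}{P(0)},\qquad \sum\frac{\varepsilon_i}{t_i-1}=-\frac{c}{P(1)},\qquad \sum\varepsilon_it_i=-c. \tag{3.5.1}$$
Since $\sum\varepsilon_i=0$, it follows that
$$\begin{pmatrix}V\log A_0& V\log A_1\\ V'\log A_0& V'\log A_1\end{pmatrix}=\begin{pmatrix}c/P(0)& -c/P(1)\\ 0& -c/P(1)\end{pmatrix}.$$
The determinant is $-c^2/N\neq 0$, so the two equations are transversal. Put
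$$\rho=\frac{dt_1\wedge\dots\wedge dt_6}{d\log A_0\wedge d\log A_1}.$$
By (3.1.1),
$$\eta|_W=\pm\frac{c^2}{N}\,\rho. \tag{3.5.2}$$

Next we compute $\nu$. We have $d\log\xi_i=-dt_i/(t_i(t_i-1))$, and so $\mathcal E=-\sum t_i(t_i-1)\,\partial/\partial t_i$. By (3.5.1), $\mathcal E\log A_1=-\sum\varepsilon_it_i=c$. Inside $\widehat T$ the variety $W$ is cut out by $A_1=1$. Hence (3.1.1) gives
$$\nu|_W=\pm c\cdot\frac{d\log\xi_1\wedge\dots\wedge d\log\xi_6}{d\log\Phi\wedge d\log A_1}=\pm\frac{c}{N^2}\,\rho. \tag{3.5.3}$$
Together, (3.5.2) and (3.5.3) show that $\eta|_W=\pm cN\nu$.

It remains to factor the denominator of (2.1.1). By (3.3.1),
$$\prod_{i\leqslant3<j}(t_i-t_j)=\prod_{i\leqslant3}Q(t_i)=\prod_{i\leqslant3}\bigl(-c\,t_i(t_i-1)\bigr)=-c^3N.$$
The factors of $c$ therefore cancel, leaving
$$\theta=\pm\frac{N}{\Delta(t_1,t_2,t_3)}\cdot\frac{N}{\Delta(t_4,t_5,t_6)}\cdot\nu^3 .$$
Finally, $\xi_i-\xi_j=(t_j-t_i)/((t_i-1)(t_j-1))$. Substituting in (1.6.1) gives $H(\xi_1:\xi_2:\xi_3)=\pm N/\Delta(t_1,t_2,t_3)$, and likewise for the second triple. $\square$

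**3.6.** *Proof of Theorem 3.2.* Let $f(u)=u(u-1)$ as before, and set
$$a(u,w)=\Bigl(\frac uw,\ \frac{u-1}{w-1},\ 1\Bigr).$$
This defines a birational map $\mathbb A^2\dashrightarrow\mathbb P^2$. In the chart $a_3=1$ its inverse is $w=(1-a_2)/(a_1-a_2)$, $u=a_1w$. The three differences of the coordinates are
$$a_1-a_2=\frac{w-u}{f(w)},\qquad a_1-a_3=\frac{u-w}{w},\qquad a_2-a_3=\frac{u-w}{w-1},$$
and $a_1a_2a_3=f(u)/f(w)$. Thus
$$H=\frac{f(u)f(w)}{(w-u)^3},\qquad \omega=\frac{(w-u)\,du\wedge dw}{f(u)f(w)},\qquad H\omega^3=\frac{(du\wedge dw)^3}{f(u)^2f(w)^2}. \tag{3.6.1}$$
In the last expression the factor $w-u$ has disappeared. This is what will allow us to regroup the variables.

Introduce birational coordinates $(u_1,u_2,v_1,v_2,\lambda)$ on $\mathbb G_m^6/\mathbb G_m$ by
$$\xi=\bigl(a(u_1,u_2),\ \lambda\,a(v_1,v_2)\bigr).$$
The involution $\xi\mapsto\xi^{-1}$ exchanges $u_1$ with $u_2$, exchanges $v_1$ with $v_2$, and inverts $\lambda$. The torus $T$ is the hypersurface $\Phi=1$, where
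$$\Phi=\lambda^3\,\frac{f(u_2)f(v_1)}{f(u_1)f(v_2)}. \tag{3.6.2}$$
Its volume form is $\nu=\pm\bigl(\omega(u_1,u_2)\wedge\omega(v_1,v_2)\wedge d\log\lambda\bigr)/d\log\Phi$. Proposition 3.5 and (3.6.1) now give
$$\theta=\pm\frac{1}{\bigl(f(u_1)f(u_2)f(v_1)f(v_2)\bigr)^2}\left(\frac{du_1\wedge du_2\wedge dv_1\wedge dv_2\wedge d\log\lambda}{d\log\Phi}\right)^3. \tag{3.6.3}$$

We now pair the four variables differently, setting
$$p=a(u_1,v_2),\qquad p'=a(u_2,v_1),\qquad \mu=\lambda\,\frac{v_1-u_2}{v_2-u_1}.$$
Both of our coordinate changes are isomorphisms over a dense open subset of the $(u_1,u_2,v_1,v_2)$-space, and $T$ dominates that space. They therefore restrict to birational maps on $T$.

By (3.6.1) and (3.6.2) we have $\Phi=\mu^3H(p')/H(p)$, so $T$ is birational to $\widetilde M$. The involution exchanges $p$ and $p'$ and inverts $\mu$, so it is $\iota$. Finally, apply the last formula of (3.6.1) to $p$ and to $p'$. Since $\mu/\lambda$ depends only on $u_1,u_2,v_1,v_2$, this turns (3.2.1) into (3.6.3). $\square$

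## 4. A pseudo-automorphism of infinite order

In this section $\operatorname{char}k\neq2$.

**4.1. Proposition.** *There is a birational self-map $g$ of $\mathbb P^2$, of infinite order, such that $H\circ g=H$ and $g^*\omega\in k^*\omega$.*

*Proof:* Consider the pencil of cubics spanned by $a_1a_2a_3$ and $\Delta(a_1,a_2,a_3)$. Its nine base points are:

- the three coordinate points $e_1,e_2,e_3$;
- at each $e_i$, the infinitely near point in the direction of the line joining $e_i$ to $(1:1:1)$;
- the points $m_1=(0:1:1)$, $m_2=(1:0:1)$, and $m_3=(1:1:0)$.

Blowing them up gives a surface $R$ on which $H$ is a relatively minimal genus one fibration.

The fibre $F_0$ over $H=0$ consists of the proper transforms of the coordinate lines and of the first exceptional curves over the $e_i$. It has type $I_6$. Since there is a multiplicative fibre, the fibration is elliptic rather than quasi-elliptic. The fibre over $H=\infty$ consists of the three lines $a_i=a_j$, and has type $IV$.

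We claim that all other fibres are irreducible. They are the proper transforms of the cubics $\Delta=s\,a_1a_2a_3$ with $s\in k^*$. Suppose that such a cubic contains a line $\Lambda$. Then $\Lambda$ is none of the six lines above, and it meets each coordinate line at a base point. The cubic is smooth at $e_i$, and its tangent there is one of the six lines, so $\Lambda$ does not pass through $e_i$. Hence $\Lambda$ contains $m_1$, $m_2$, and $m_3$. But the determinant of these three points is $2\neq0$. This proves the claim.

Let $O$ be the exceptional curve over $m_3$, and $\Sigma$ the last exceptional curve over $e_1$. These are disjoint sections, and we take $O$ as the origin. They meet adjacent components of the $I_6$ fibre, and different components of the $IV$ fibre.

Shioda's formula [Sh, Theorem 8.6] gives the height of a section $\Sigma$ as $2\chi(\mathcal O_R)+2(\Sigma\cdot O)$ minus a correction for each reducible fibre. The correction is $i(n-i)/n$ for the $i$-th component of an $I_n$ fibre, and $2/3$ for a non-identity component of a $IV$ fibre. In our case the height is
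$$2-\tfrac56-\tfrac23=\tfrac12\neq0,$$
so $\Sigma$ is not a torsion section.

Let $g$ be translation by $\Sigma$. It is an automorphism of $R$ of infinite order which preserves every fibre. The divisor of $\omega$ on $R$ is $-F_0$. Hence $g^*\omega$ has the same divisor as $\omega$, and is a constant multiple of it. $\square$

**4.2.** *Proof of Theorem 1.4.* Consider the birational map $\widetilde\varphi(p,p',\mu)=(gp,gp',\mu)$. It preserves the functions $H(p)$, $H(p')$, and $\Phi$, and multiplies $\omega(p)\wedge\omega(p')\wedge d\log\mu$ by a nonzero constant. It therefore restricts to a birational self-map of $\widetilde M$ which multiplies the form (3.2.1) by a nonzero constant.

This map commutes with $\iota$. By Theorem 3.2 it descends to a birational self-map $\varphi$ of $M$ with $\varphi^*\theta\in k^*\theta$. By Proposition 2.3(*b*), $\varphi$ is a pseudo-automorphism.

If $\varphi^n$ is the identity, then $\widetilde\varphi^{\,n}$ is the identity or $\iota$ on $\widetilde M$. Since $\widetilde M$ dominates $\mathbb P^2\times\mathbb P^2$, the map $g^n\times g^n$ is then the identity or the exchange of factors. The second is impossible, and the first forces $n=0$. $\square$

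**4.3.** *Proof of Theorem 1.5.* (*a*) We first show that some $D_{ijl}$ has infinite orbit. The map $\varphi$ permutes the $D_{ij}$, since these are the poles of $\theta$. If every $D_{ijl}$ had finite orbit, some positive power $\psi$ of $\varphi$ would preserve every boundary divisor.

Let $y$ be a cross-ratio of four of the marked points. The divisors of $y$ and $1-y$ are supported on the boundary. So $\psi^*y=\alpha y$ and $\psi^*(1-y)=\beta(1-y)$ for constants $\alpha$ and $\beta$. Adding these equations gives $\alpha=\beta=1$. The cross-ratios generate $k(M)$, so $\psi$ is the identity, contradicting Theorem 1.4.

Next we recall why $D=D_{ijl}\cong\mathbb P^1\times\overline M_{0,5}$ spans an extremal ray. Let $\gamma$ be the class of the curves $\mathbb P^1\times\{\mathrm{pt}\}$. Then $D\cdot\gamma=-1$. These curves cover $D$, so every other prime divisor meets $\gamma$ nonnegatively. In particular, no other prime divisor lies on the ray of $D$.

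Since $\overline{\operatorname{Eff}}(M)$ contains no line, passing to limits shows that each of its elements has the form $bD+G$, with $b\geqslant0$, $G$ pseudoeffective, and $G\cdot\gamma\geqslant0$. Suppose that $D=(b_1D+G_1)+(b_2D+G_2)$ is a sum of two such classes. Then
$$(1-b_1-b_2)D=G_1+G_2 .$$
Intersecting with $\gamma$ gives $1-b_1-b_2\leqslant0$. As the cone contains no line, $G_1=G_2=0$. So $D$ is extremal.

The images of $D$ under powers of $\varphi$ have the same two properties: each spans an extremal ray, and is the only prime divisor on that ray. An infinite orbit therefore gives infinitely many extremal rays.

(*b*) Let $\pi\colon\overline M_{0,n}\to M$ be a forgetful map and $A$ a very ample class on $\overline M_{0,n}$. The linear map $G\mapsto\pi_*(G\cdot A^{n-7})$ preserves pseudoeffectivity, and takes $\pi^*L$ to a positive multiple of $L$. Hence $L$ is pseudoeffective if and only if $\pi^*L$ is. So $\overline{\operatorname{Eff}}(M)$ is a linear section of $\overline{\operatorname{Eff}}(\overline M_{0,n})$, and by (*a*) the latter cone is not polyhedral. By §1.1, $\overline M_{0,n}$ is not a Mori dream space. $\square$

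**4.4. Remarks.** (1) In characteristic $2$ the points $m_1,m_2,m_3$ are collinear, and $R$ has a third reducible fibre. The Shioda–Tate formula then shows that its Mordell–Weil group is finite, so $g$ has finite order.

(2) The nef cone of $M$ is polyhedral over $\mathbb C$ [KMc]. This is consistent with Theorem 1.4, since $\varphi$ is not biregular and does not preserve the nef cone.

## 5. The Hilbert square of a K3 surface

In this section $k=\mathbb C$, and $S$, $Y$, and $\tau$ are as in §1.7.

**5.1. The action of $\tau$.** The triple cover $z^3=f(u)f(w)$ has nine singular points, each locally of the form $z^3=xy$. Over each of them lie two curves of $S$. One meets the proper transform of $x=z=0$ and the other that of $y=z=0$, so $\tau$ preserves both. These $18$ curves and the pullbacks of the two rulings span a lattice of rank $20$. Hence $\tau$ acts trivially on $\operatorname{Pic}(S)$.

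By [B1], $\operatorname{Pic}(Y)=\operatorname{Pic}(S)\oplus\mathbb Z\delta$, where $2\delta$ is the exceptional divisor of the Hilbert–Chow morphism. So $\tau$ also acts trivially on $\operatorname{Pic}(Y)$. Since $b_2(Y)=23$,
$$H^2(Y,\mathbb C)=\operatorname{Pic}(Y)_{\mathbb C}\oplus H^{2,0}\oplus H^{0,2}, \tag{5.1.1}$$
and the last two summands are lines.

The holomorphic $2$-form on $S$ is $\sigma=du\wedge dw/z^2$. The form $\operatorname{pr}_1^*\sigma\wedge\operatorname{pr}_2^*\sigma$ on $S\times S$ descends to a nowhere vanishing $4$-form $\Omega$ on $Y$ [B1]. The automorphism $\tau$ multiplies $\Omega$ by a primitive cube root of unity.

**5.2. Proposition.** *There is an isomorphism $\mathbb C(M)\cong\mathbb C(Y)^{\tau}$ under which $\theta$ pulls back to a nonzero constant multiple of $\Omega^3$.*

*Proof:* Write the coordinates on the two factors of $S\times S$ as $(u_1,v_2,z)$ and $(u_2,v_1,z')$. The invariants of the diagonal action of $\tau$ are generated by $u_1,u_2,v_1,v_2$, and $\lambda=z/z'$, subject to
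$$\lambda^3=\frac{f(u_1)f(v_2)}{f(u_2)f(v_1)}.$$
By (3.6.2) this is the function field of $T$. The exchange of factors acts as the involution of §3.6. Taking invariants gives $\mathbb C(Y)^\tau=\mathbb C(M)$.

The residue in (3.6.3) is $\pm\frac13\,du_1\wedge du_2\wedge dv_1\wedge dv_2$, and $\sigma^3=(du\wedge dw)^3/(f(u)f(w))^2$. Hence $\theta=\pm\Omega^3/27$. $\square$

**5.3.** *Proof of Theorem 1.8.* Choose a nonzero rational $4$-form $\alpha$ on $M$. The function $\Omega/\alpha$ is an eigenvector of $\tau$ with nontrivial eigenvalue. By Proposition 5.2,
$$\mathbb C(Y)=\mathbb C(M)\Bigl(\sqrt[3]{\theta/\alpha^3}\Bigr). \tag{5.3.1}$$

(*a*) Put $Z=Y/\langle\tau\rangle$. Let $v$ be a divisorial valuation of $\mathbb C(M)$, and $\tilde v$ a divisorial valuation of $\mathbb C(Y)$ above it, with ramification index $e\in\{1,3\}$. The ramification formula reads
$$3\operatorname{ord}_{\tilde v}(\Omega)+3=e\bigl(\operatorname{ord}_v(\theta)+3\bigr). \tag{5.3.2}$$
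The valuation $v$ comes from a divisor on $Z$ exactly when $\tilde v$ comes from a divisor on $Y$. Since $Y$ is smooth and $\Omega$ has no zeros, this happens exactly when $\operatorname{ord}_{\tilde v}(\Omega)=0$.

If $\operatorname{ord}_v(\theta)=0$, then $3$ divides $v(\theta/\alpha^3)$. So $e=1$ by (5.3.1), and $\operatorname{ord}_{\tilde v}(\Omega)=0$ by (5.3.2).

Conversely, suppose that $\operatorname{ord}_{\tilde v}(\Omega)=0$. By Lemma 2.2 and Proposition 2.3(*a*) we always have $\operatorname{ord}_v(\theta)\geqslant-1$. So (5.3.2) forces $e=1$ and $\operatorname{ord}_v(\theta)=0$.

The prime divisors of $Z$ thus correspond to the valuations with $\operatorname{ord}_v(\theta)=0$. By §2 these are the prime divisors of $M$ other than the $D_{ij}$.

(*b*) We first show that
$$\operatorname{PsAut}(M)=\{\psi\in\operatorname{Bir}(M)\mid\psi^*\theta\in\mathbb C^*\theta\}. \tag{5.3.3}$$
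One inclusion is Proposition 2.3(*b*). If $\psi$ is a pseudo-automorphism, then $\psi^*\theta$ vanishes along no divisor of $M$, so the function $\theta/\psi^*\theta$ has poles only along the $D_{ij}$. By (*a*) it has no poles on the normal projective variety $Z$, and is therefore constant.

Since $K_Y$ is trivial, every birational self-map of $Y$ is a pseudo-automorphism, and acts on $H^2(Y,\mathbb C)$ preserving the three summands in (5.1.1). This action is faithful. Indeed, a map acting trivially preserves an ample class and so is biregular, and $\operatorname{Aut}(S^{[2]})$ acts faithfully on $H^2$ by [B2, Proposition 10]. As $\tau$ acts by a scalar on each summand, it is central in $\operatorname{Bir}(Y)$.

Every element of $\operatorname{Bir}(Y)$ therefore descends to $M$. It multiplies $\Omega$ by a scalar, so by (5.3.3) we obtain a homomorphism $\operatorname{Bir}(Y)\to\operatorname{PsAut}(M)$. Its kernel is the Galois group $\langle\tau\rangle$.

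If $\psi\in\operatorname{PsAut}(M)$, then by (5.3.3) the function $\psi^*(\theta/\alpha^3)$ equals $\theta/\alpha^3$ times a cube in $\mathbb C(M)$. So $\psi$ lifts to the extension (5.3.1), and the homomorphism is surjective.

(*c*) By (*a*), pushing forward divisors identifies the class group $\operatorname{Cl}(Z)$ with the quotient of $\operatorname{Pic}(M)$ by the $D_{ij}$, and maps the effective classes onto the effective classes. Pullback along the finite map $Y\to Z$ identifies $\operatorname{Cl}(Z)_{\mathbb Q}$ with $\operatorname{Pic}(Y)_{\mathbb Q}^{\tau}=\operatorname{Pic}(Y)_{\mathbb Q}$. It also identifies the effective cones, because an effective divisor $G$ on $Y$ has the same class as the invariant $\mathbb Q$-divisor $\frac13(G+\tau G+\tau^2G)$. $\square$

**5.4. Remarks.** (1) Vinberg [Vi] showed that $\operatorname{Aut}(S)$ contains a free product of twelve groups of order $2$. This subgroup has no element of order $3$, so it embeds in $\operatorname{PsAut}(M)$. In particular $\operatorname{PsAut}(M)$ contains nonabelian free groups.

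(2) Through Theorem 1.8(*c*), the Beauville–Bogomolov form gives an invariant quadratic form of signature $(1,20)$ on the quotient of $\operatorname{Pic}(M)_{\mathbb R}$ by the $D_{ij}$. By [Bo], the closure of the projected effective cone is spanned by the closed positive cone of this form and the prime divisors of $Y$ of negative square.

(3) Read in the other direction, Theorem 1.8 shows that $S^{[2]}/\langle\tau\rangle$ is rational, and that it carries a faithful birational action of $\mathfrak S_7$.
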